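\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{property}[theorem]{Property}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}
\newtheorem{difficulty}{Difficulty}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\epsilon}

\title[Repeated passages through Dirac points]{Bloch electrons in a weak electric field: the kinetic limit of repeated passages through Dirac points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Schr\"odinger's equation with a honeycomb potential of period $\eps$ and a uniform electric field, for times of order $\eps^{-1/2}$. This is the time needed for Landau--Zener transitions at the Dirac points to excite a fixed fraction of a filled band. For a constant field, drawn from any probability density, we prove that the excited fraction has a universal limit law as $\eps\downarrow0$. The limit is built from a product of Landau--Zener matrices over a random lattice. The phases between transitions do not become independent: given the lattice, nine random angles determine all of them. The limit starts, on average, at Schwinger's rate, but it does not obey Zener's rate equation. We then prove that the rate equation does hold for a typical smooth field which turns slowly.
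\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the semiclassically scaled Schr\"odinger equation on $\R^2$,
\begin{equation}\label{pde}
i\eps\partial_t\psi^\eps=-\tfrac12\eps^2\Delta\psi^\eps+V\Big(\frac x\eps\Big)\psi^\eps-F\cdot x\,\psi^\eps,\qquad 0<\eps\ll1 .
\end{equation}
The vector $F$ is a uniform electric field. The potential $V$ is smooth and periodic, and two of its Bloch bands touch conically at the vertices of the Brillouin zone, as in graphene. These vertices are called Dirac points.

An electron in an isolated band stays in that band while its quasi-momentum moves along the line $p+Ft$ \cite{PST,CS}. Watson and Weinstein \cite{WW} determined what happens at a band crossing in one dimension, and named Dirac points as the next case. The passage through a single conical crossing is governed by the Landau--Zener formula \cite{Ha,FG,CdV,LT}; see \cite{FM} for a model of graphene. These results on crossings concern bounded time intervals.

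A transition is likely only when the line comes within $O(\sqrt\eps)$ of a Dirac point. In bounded time this happens to a fraction $O(\sqrt\eps)$ of the states. The band as a whole responds at times $t\sim\eps^{-1/2}$, far beyond the Ehrenfest time $\ln1/\eps$. By then an electron has crossed about $\eps^{-1/2}$ Brillouin zones, and the waves created at different Dirac points interfere.

\begin{problem}
Start \eqref{pde} with the lower band filled. Does the fraction $\cN^\eps$ of electrons in the upper band have a limit for $t\sim\eps^{-1/2}$, and what governs it?
\end{problem}

If one treats successive transitions as independent and ignores interference, one obtains, in a rescaled time $\tau$, what we call Zener's rate equation:
\begin{equation}\label{zener}
\frac{d\cN}{d\tau}=2(1-2\cN),\qquad \cN(\tau)=\tfrac12(1-e^{-4\tau}).
\end{equation}
Our results, stated precisely in Section \ref{results}, are as follows.
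\begin{enumerate}
\item \textbf{The kinetic limit in a constant field; Theorem \ref{main}.} If $F$ is drawn from a density, then $\cN^\eps$ converges in law. The limit is explicit and depends neither on $V$ nor on the density. Both assumptions behind \eqref{zener} fail in it.
\item \textbf{Schwinger's rate and the failure of the rate equation; Theorem \ref{props}.} The mean of the limit has the initial slope predicted by \eqref{zener}. However, the limit is random, and the probability that the band is still almost full at time $\tau$ is at least $c/(\tau\sqrt{\ln\tau})$.
\item \textbf{The rate equation in a turning field; Theorem \ref{turn}.} For a typical smooth field which varies on the time scale $\eps^{-1/2}$, the fraction $\cN^\eps$ converges to \eqref{zener}. No disorder in the crystal, heat bath or random phase assumption is needed.
\end{enumerate}

The problem has a large physics literature. The initial rate, proportional to $|F|^{3/2}$, is that of Schwinger pair creation \cite{ACM,DM}. Bloch oscillations through Dirac points were observed in \cite{Ta} and studied numerically in \cite{KB}. Products of Landau--Zener matrices are a standard approximation \cite{SAN}. The closest work is that of Crowley, Martin and Chandran \cite{CMC}. For a model with one Dirac point they identified the same time scale, and proposed universal scaling functions on the basis of Kibble--Zurek arguments and numerics. Theorem \ref{main} establishes such a scaling limit for honeycomb operators, in the sense of convergence in law. We know of no earlier rigorous limit theorem on this time scale.

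Our use of random lattices comes from the work of Marklof and Str\"ombergsson on the periodic Lorentz gas \cite{MS}. The slow decay in (2) is caused by free channels, as in \cite{BGW}. The independence produced by a random curve in (3) is in the spirit of Sinai \cite{Si}. The main new step is the analysis of the phases. They have size $\eps^{-3/2}$ and must be found modulo $2\pi$. This leads to small divisor sums related to those in \cite{Ke,DF,BFH}, and we prove the estimates that we need for them.

\subsection{Notation}
The periods of $V$ form a lattice $\Lambda$, with reciprocal lattice $\Lambda^*$. The Brillouin zone $\cB$ is a fundamental parallelogram of $\Lambda^*$, and units are chosen so that it has area $1$. Fourier series of $\Lambda^*$-periodic functions use the characters $e^{2\pi im\cdot p}$, $m\in\cL:=\Lambda/2\pi$. The rotation of a vector $e$ by $\pi/2$ is $e^\perp$. We write $X\lesssim Y$ for $X\le CY$, and $X=O_P(a)$ if the random variables $X/a$ are tight. We fix a smooth $\varphi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

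\section{Review of Floquet--Bloch theory and of a single Landau--Zener transition}

\subsection{Floquet--Bloch theory}
Let $H(p)=\frac12(p-i\nabla_z)^2+V(z)$ on $L^2(\R^2/\Lambda)$. For $\gamma\in\Lambda^*$, multiplication by $e^{-i\gamma\cdot z}$ intertwines $H(p)$ and $H(p+\gamma)$. We assume the following throughout.

\begin{property}[Dirac pair]\label{dirac}
The potential $V$ is smooth, real and even. There are consecutive eigenvalues $E_-(p)\le E_+(p)$ of $H(p)$, a point $K\notin\Lambda^*$ with $3K\in\Lambda^*$, and $v>0$ such that:
\begin{enumerate}[label=\emph{(A\arabic*)}]
\item for every $p$, the pair $E_\pm(p)$ is separated from the other eigenvalues;
\item $g:=(E_+-E_-)/v$ vanishes exactly on $\cK:=(K+\Lambda^*)\cup(-K+\Lambda^*)$;
\item $g(\pm K+\kappa)=2|\kappa|+o(|\kappa|)$.
\end{enumerate}
\end{property}

This holds for the lowest two bands of a honeycomb potential in the strong binding regime \cite[Theorems 6.1 and 6.2]{FLW}. The function $g$ is even and periodic, and $g^2$ is smooth. With $\rho(p)=\operatorname{dist}(p,\cK)$, it follows that
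\begin{equation}\label{symbol}
|\partial^\alpha g|\lesssim\rho^{1-|\alpha|},\qquad |\partial^\alpha(g-2\rho)|\lesssim\rho^{2-|\alpha|}\ \text{ near }\cK .
\end{equation}
We put $\sigma_k=\pm1$ for $k\in\pm K+\Lambda^*$.

Allow $F$ to depend on time, and let $p(t)=p+\int_0^tF$. Then $e^{ip(t)\cdot x/\eps}u(x/\eps,t)$ solves \eqref{pde} exactly when
\begin{equation}\label{fiber}
i\eps\,\partial_tu=H(p(t))u .
\end{equation}
The evolution \eqref{pde} is the direct integral of these evolutions over $p\in\cB$. Let $u(0)$ be a normalized eigenfunction for $E_-(p)$. Let $Z^\eps$ be the squared norm of the projection of $u(t)$ on the eigenspace of $E_+(p(t))$. The excited fraction of a filled band is
\[
\cN^\eps=\int_\cB Z^\eps\,dp .
\]
It is also the transition probability of any wavepacket in the lower band, averaged over translations of its quasi-momentum.

\subsection{The Landau--Zener matrix}
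For $b\ne0$, let $S(b,\theta)\in SU(2)$ be the propagator from $s=-\infty$ to $s=\infty$ of
\begin{equation}\label{LZ}
\frac{dc}{ds}=\frac{b}{2(s^2+b^2)}\begin{pmatrix}0&e^{i\phi}\\-e^{-i\phi}&0\end{pmatrix}c,
\qquad \phi=\theta+2\int_0^s\sqrt{y^2+b^2}\,dy .
\end{equation}
This is the Schr\"odinger equation for $\left(\begin{smallmatrix}s&-b\\-b&-s\end{smallmatrix}\right)$, written in the instantaneous eigenbasis. A change of $\theta$ conjugates $S$ by a diagonal matrix. We have
\begin{equation}\label{LZf}
|S_{12}(b,\theta)|^2=e^{-\pi b^2},\qquad \|S(b,\theta)-I\|\lesssim b^{-2}.
\end{equation}
The equality is the Landau--Zener formula \cite{Ze}. The bound is a case of \eqref{ibp} below.

\section{Statement of results on long-time dynamics}\label{results}

\subsection{The kinetic time scale}
Put
\[
e=F/|F|,\qquad r=(\eps|F|/v)^{1/2},\qquad \tau=\int_0^tr|F|\,dt' .
\]
From now on $Z^\eps$ and $\cN^\eps$ are regarded as functions of $\tau$. The path has a \emph{passage} by $k\in\cK$ at time $t_k$, with \emph{impact parameter} $b_k$, if $k-p(t_k)=rb_ke^\perp$. The phase of this passage is $\Theta_k=\Theta(t_k)$, where
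\[
\Theta(t)=\frac v\eps\int_0^tg(p(t'))\,dt' .
\]
Section \ref{reduction} reduces \eqref{fiber} to a product of the matrices $S$ over passages. For a constant field, two difficulties remain.

\begin{difficulty}
The times and impact parameters of the passages depend on the arithmetic of $e$, and are strongly correlated.
\end{difficulty}

\begin{difficulty}
The phases $\Theta_k$ diverge, but infinitely many integer combinations of them stay bounded. The corresponding interference terms are not removed by averaging.
\end{difficulty}

\subsection{Resolution of Difficulty 1; a random honeycomb}
Let
\[
\Gamma=\{T\in SL_2(\R):T\Lambda^*=\Lambda^*,\ TK-K\in\Lambda^*\}.
\]
This group has finite index in a conjugate of $SL_2(\Z)$. Fix a fundamental domain $\mathcal F$ for $SL_2(\R)/\Gamma$ whose boundary has measure zero. Draw $A\in\mathcal F$ from normalized Haar measure and, independently, $w$ uniformly from $\cB$. The limiting passages are
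\begin{equation}\label{points}
(\tau_k,b_k)=A(k-w),\qquad k\in\cK .
\end{equation}
For each fixed $A$, these points have intensity $2\,d\tau\,db$.

\subsection{Resolution of Difficulty 2; the limiting phases}
Each passage shifts the phases of all later passages. For $B\ge1$, define
\begin{equation}\label{thetaB}
\begin{split}
f_B(b)&=-\frac1{2\pi^2}\int_\R\frac{1-\varphi(B|y|)}{|y|^3}\,e^{2\pi iyb}\,dy,\\
\theta^B_k&=\sum_{k'\in\cK}f_B(b_{k'})\big[h(\tau_k-\tau_{k'})-h(-\tau_{k'})\big],
\end{split}
\end{equation}
where $h$ is the Heaviside function with $h(0)=\frac12$. The function $f_B$ decays rapidly and has the singularity $-2b^2\ln|b|$ at $0$. To $\theta^B_k$ we add
\begin{equation}\label{poly}
P(k)=c+\ell(k)+\sigma_k\big(a(k)+q(k)\big)\pmod{2\pi}.
\end{equation}
Here $c$ is a constant, $\ell$ a linear form, $a$ an affine function and $q$ a quadratic form. Since $3\cK\subset\Lambda^*$, the functions of these four types, restricted to $\cK$ and reduced modulo $2\pi$, form tori of dimensions $1,2,3,3$. We take $c,\ell,a,q$ uniform on these tori, independent of each other and of $(A,w)$. Set
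\begin{equation}\label{limit}
Z_B(\tau)=\Big|\Big(\prod_{0<\tau_k\le\tau}S\big(b_k,\theta^B_k+P(k)\big)\Big)_{12}\Big|^2,
\qquad \cN_B(\tau)=\E[Z_B(\tau)\mid A,\ell,q].
\end{equation}
In all such products, later times stand on the left. By \eqref{LZf} the product converges absolutely. Dropping the factors with $|b_k|>R$ changes it by $O(\tau/R)$ in mean, whatever the phases are. The group $SL_2(\R)$ acts transitively on the pairs $(\Lambda^*,K+\Lambda^*)$, so the laws of $Z_B$ and $\cN_B$ do not depend on the crystal.

\subsection{The main theorem}

\begin{theorem}\label{main}
Assume Property \ref{dirac}. Let the field $F$ be constant in time and drawn from any probability density on $\R^2$.
\begin{enumerate}
\item As $B\to\infty$, the processes $\cN_B$ converge in law, in $C[0,\tau_0]$ for every $\tau_0$, to a process $\cN$. As $\eps\downarrow0$, the excited fraction $\cN^\eps$ converges to $\cN$ in the same sense.
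\item Let $p$ be uniform on $\cB$ and independent of $F$. The finite-dimensional distributions of $Z^\eps$ as $\eps\downarrow0$, and of $Z_B$ as $B\to\infty$, have a common limit.
\end{enumerate}
The limits do not depend on $V$, on the density of $F$, or on $\varphi$.
\end{theorem}

The proof also shows that the phases converge jointly with the passages. Given $(A,w)$, the limiting phases are uniformly distributed on a coset of the nine-dimensional torus \eqref{poly}; see Remark \ref{coset}.

\begin{theorem}\label{props}
The limit $\cN$ has the following properties.
\begin{enumerate}
\item $\E\,\cN(\tau)=2\tau+O(\tau^2\ln1/\tau)$ as $\tau\downarrow0$.
\item For each $\delta>0$ there is $c_\delta>0$ such that, for $\tau\ge2$,
\[
\mathbb P\Big(\sup_{[0,\tau]}\cN\le\delta\Big)\ge\frac{c_\delta}{\tau\sqrt{\ln\tau}} .
\]
\end{enumerate}
In particular $\cN$ is not deterministic, and at every $\tau>0$ it differs from \eqref{zener} with positive probability.
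\end{theorem}

\begin{remark}
Part (1) corresponds to $\eps^{1/2}|F|^{3/2}/(4\pi^2v^{1/2})$ pairs per cone, per unit of $t$ and per unit area in $z$. This is Schwinger's rate. We do not determine the behavior of $\E\,\cN(\tau)$ as $\tau\to\infty$, and we do not assert convergence for an individual $F$.
\end{remark}

\subsection{Slowly turning fields}
We describe a slowly varying field by a curve $C:[0,1]\to\R^2$ with $C'\ne0$ and a clock rate $\eta:[0,1]\to(0,\infty)$:
\begin{equation}\label{curve}
F=\frac{C'(s)}{\eta(s)}\quad\text{at time}\quad t=\eps^{-1/2}\int_0^s\eta .
\end{equation}
Every nonvanishing smooth field $F(\sqrt\eps t)$ has this form. Fix any smooth pair $(C_0,\eta_0)$ of this kind, and perturb it:
\begin{equation}\label{series}
(C,\eta)=(C_0,\eta_0)+\sum_{j\ge0}\lambda_j\xi_j\phi_j .
\end{equation}
The $\xi_j$ are independent and uniform on $[-1,1]^3$. The $\phi_j$ are smooth, and $\phi_0(s)=s$. For each pair of rational intervals $I\Subset I'\subset(0,1)$, some $\phi_j\ge0$ equals $1$ on $I$ and is supported in $I'$. The $\lambda_j>0$ are any numbers so small that the series converges absolutely in every $C^n$ norm and $|C'|,\eta\ge c>0$. Thus the perturbation is arbitrarily small in $C^\infty$ and does not depend on $\eps$.

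\begin{theorem}\label{turn}
Assume Property \ref{dirac}, and let the field be given by \eqref{curve} and \eqref{series}. Then, as $\eps\downarrow0$,
\[
\sup_\tau\big|\cN^\eps(\tau)-\tfrac12(1-e^{-4\tau})\big|\to0\quad\text{in probability},
\]
where $\tau$ ranges over the values corresponding to $s\in[0,1]$.
\end{theorem}

\section{Reduction to a product of Landau--Zener matrices}\label{reduction}

In this section $F$ is a smooth function of $\sqrt\eps t$, possibly constant, and $\tau$ is bounded. The estimates are uniform when $F$ is bounded in $C^\infty$ and $|F|$ is bounded below. We write $\E_p$ for the average over $p\in\cB$.

Fix $R\ge1$, and call a passage \emph{near} if $|b|\le R$. The map $(t,b)\mapsto\int_0^tF+rbe^\perp$ has Jacobian $r|F|(1+o(1))$ for $|b|\le R$. There are two Dirac points per unit area. Hence, under $\E_p$,
\begin{equation}\label{flux}
\text{near passages have intensity }(2+o(1))\,d\tau\,db .
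\end{equation}

\begin{lemma}\label{product}
There are numbers $\pi_k\in\{0,\pi\}$, $k\in\cK$, and a homomorphism $\varpi:\Lambda^*\to\{\pm1\}$, depending only on $V$, such that $e^{i\pi_{k+\gamma}}=\varpi(\gamma)e^{i\pi_k}$ and
\begin{equation}\label{approx}
\E_p\bigg|Z^\eps(\tau)-\Big|\Big(\prod_{0<\tau_k\le\tau,\ |b_k|\le R}S(b_k,\Theta_k+\pi_k)\Big)_{12}\Big|^2\bigg|\le\frac{C\tau}R+o(1).
\end{equation}
The product is over passages. Moreover $|\cN^\eps(\tau)-\cN^\eps(\tau')|\le C|\tau-\tau'|+o(1)$, uniformly in $\tau,\tau'$.
\end{lemma}

\begin{proof}
\emph{Step 1: two bands.} Let $\Pi(t)$ be the spectral projection of $H(p(t))$ for $E_\pm$. Let $W$ solve $\dot W=[\dot\Pi,\Pi]W$, $W(0)=I$. The adiabatic theorem \cite{Ka}, \cite[Theorem 2.2]{Te} states that a normalized solution of \eqref{fiber} starting in $\operatorname{Ran}\Pi(0)$ is within $C\eps(1+t)$ of $Wy$. Here $y$ solves $i\eps\dot y=W^*HWy$ in $\operatorname{Ran}\Pi(0)$. The constant is uniform by (A1) and periodicity, so the error is $O(\sqrt\eps)$.

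The conjugation $u(z)\mapsto\overline{u(-z)}$ commutes with every $H(p)$, and hence with $W$. Its fixed vectors in the two bands form a real plane bundle over $\R^2$, which we orient. In an oriented real orthonormal basis of $\operatorname{Ran}\Pi(0)$, the traceless part of $W^*HW$ is
\[
\begin{pmatrix}\operatorname{Re}\zeta&\operatorname{Im}\zeta\\ \operatorname{Im}\zeta&-\operatorname{Re}\zeta\end{pmatrix},\qquad \zeta=\tfrac12vg\,e^{i\vartheta}.
\]
For almost every $p$ the path avoids $\cK$, and we choose $\vartheta$ continuous. The eigenvectors are $(\cos\frac\vartheta2,\sin\frac\vartheta2)$ and $(-\sin\frac\vartheta2,\cos\frac\vartheta2)$. Expanding $y$ in them and removing the dynamical phases gives $Z^\eps=|Y_{12}(t,0)|^2+O(\sqrt\eps)$, where $Y$ is the propagator of
\begin{equation}\label{two}
\dot c=\frac{\dot\vartheta}2\begin{pmatrix}0&e^{i\Theta}\\-e^{-i\Theta}&0\end{pmatrix}c .
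\end{equation}

\emph{Step 2: the angle.} Since $\dot\zeta$ and $\ddot\zeta$ are bounded, $|\dot\vartheta|\lesssim\rho^{-1}$ and $|\ddot\vartheta|\lesssim\rho^{-2}$. Near $k\in\cK$, choose a smooth oriented real orthonormal frame. In this frame $\zeta$ is a smooth function of the quasi-momentum. By (A3), its differential at $k$ is $v$ times an isometry. Let $e^{i\pi_k}$ be the determinant of that isometry. The frame carried by $W$ rotates at bounded speed relative to the chosen one. Therefore, near $k$,
\begin{equation}\label{angle}
\dot\vartheta=e^{i\pi_k}\frac d{dt}\arg(p(t)-k)+O(1).
\end{equation}
Multiplication by $e^{-i\gamma\cdot z}$ either preserves or reverses the orientation of the bundle. This defines $\varpi(\gamma)$.

\emph{Step 3: between near passages.} Put $\beta=\dot\vartheta/\dot\Theta$. One integration by parts in \eqref{two}, together with unitarity, gives
\begin{equation}\label{ibp}
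\|Y(t,t')-I\|\lesssim|\beta(t)|+|\beta(t')|+\int_{t'}^t\big(|\dot\beta|+|\beta\dot\vartheta|\big).
\end{equation}
Here $|\beta|\lesssim\eps\rho^{-2}$, and the integrand is $O(\eps\rho^{-3})$.

Around each near passage, put $s=|F|(t-t_k)/r$, with $F$ and $r$ evaluated at $t_k$, and remove the interval $|s|\le R$. For small $\eps$ these intervals are disjoint, and $\rho\ge Rr/2$ outside them. Apply \eqref{ibp} to the remaining parts of $[t',t]$. The integrals have total mean at most
\[
C\eps(t-t')\int_{\cB\cap\{\rho\ge cR\sqrt\eps\}}\rho^{-3}\,dp\lesssim(\tau-\tau')/R .
\]
Each removed interval produces boundary terms $O(R^{-2})$. By \eqref{flux}, their sum also has mean $O((\tau-\tau')/R)$. The endpoints $t'$ and $t$ contribute $o(1)$, because $\rho\ge\eps^{1/4}$ there with probability $1-o(1)$.

\emph{Step 4: at a near passage.} For $|s|\le R$ we have $p(t)-k=r(se-b_ke^\perp+O(\eps s^2))$, and this expansion may be differentiated once in $s$. By \eqref{symbol} and \eqref{angle}, the coefficient of \eqref{two}, written in the variable $s$, differs from that of \eqref{LZ} with $\theta=\Theta_k+\pi_k$ by $o(1)$ in $L^1[-R,R]$. This is uniform in $0<|b_k|\le R$. By \eqref{ibp} applied to \eqref{LZ}, the propagator of \eqref{LZ} over $[-R,R]$ is $S+O(R^{-2})$.

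Errors in a product of unitary matrices add. So $Y(t,t')$ differs from the product over near passages in $(t',t]$ by $C(\tau-\tau')/R+o(1)$ in mean. Taking $t'=0$ gives \eqref{approx}. Taking $R=1$ and using \eqref{flux} gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{main} on the kinetic limit in a constant field}

By approximation in total variation, we may assume that the density of $F$ is bounded and has compact support in $\R^2\setminus\{0\}$. To compute moments of $\cN^\eps$, we follow $J$ copies of the electron in the same field. Their initial quasi-momenta $p_1,\dots,p_J$ are independent and uniform on $\cB$.

\subsection{Reduction to a statement about phases}
Define $D\in SL_2(\R)$ by $D\kappa=(r\,e\cdot\kappa,\ r^{-1}e^\perp\cdot\kappa)$. Write $D=A^\eps T$ with $A^\eps\in\mathcal F$ and $T\in\Gamma$. Let $w_i^\eps\in\cB$ represent $Tp_i$ modulo $\Lambda^*$. The $w_i^\eps$ are uniform, and independent of each other and of $F$.

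We use the equidistribution of expanding circles \cite{EM}, \cite[Section 5]{MS}: if $e$ has a density on the circle, the law of $D\Gamma$ tends to the Haar probability measure on $SL_2(\R)/\Gamma$ as $r\downarrow0$. Conditioning on $|F|$, we obtain
\begin{equation}\label{equi}
(A^\eps,w^\eps)\to(A,w)\quad\text{in law},
\end{equation}
where now $w=(w_1,\dots,w_J)$ is uniform on $\cB^J$.

For $k\in\cK$, give the label $(i,k)$ to the passage of copy $i$ by the Dirac point $\tilde k=p_i+T^{-1}(k-w_i^\eps)$. Then $\sigma_{\tilde k}=\sigma_k$, and
\begin{equation}\label{labels}
(\tau_{ik},b_{ik})=A^\eps(k-w_i^\eps),\qquad \Theta_{ik}=r^{-2}\int_0^{\tau_{ik}/r}g(p_i+se)\,ds .
\end{equation}
Let $\theta^\eps_{ik}=\Theta_{ik}+\pi_{\tilde k}+c_i$, where the $c_i$ are independent uniform angles. They do not affect the modulus in \eqref{approx}. In the limit model, the $J$ copies share $(A,\ell,q)$ and have independent $(w_i,c_i,a_i)$.

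Let $\nu=(\nu_{ik})$ be a finitely supported family of integers, and write $\nu(y)=\sum\nu_{ik}y_{ik}$. Call $\nu$ \emph{resonant} if
\begin{equation}\label{res}
\begin{gathered}
\sum_k\nu_{ik}=0,\qquad\sum_k\nu_{ik}\sigma_k=0,\qquad\sum_k\nu_{ik}\sigma_kk=0\qquad\text{for each }i,\\
\nu(k)=0,\qquad\nu(\sigma\,k\otimes k)=0 .
\end{gathered}
\end{equation}
By \eqref{poly}, $\E e^{i\nu(P)}$ equals $1$ if $\nu$ is resonant and $0$ otherwise.

\begin{proposition}\label{phases}
For every bounded continuous $\Psi$ and every $\nu$,
\[
\lim_{B\to\infty}\limsup_{\eps\downarrow0}\Big|\E\,\Psi(A^\eps,w^\eps)e^{i\nu(\theta^\eps)}-\E\,\Psi(A,w)e^{i\nu(\theta^B+P)}\Big|=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{phases}]
The first expectation does not depend on $B$, and the second does not depend on $\eps$. Hence both converge, to the same limit. The phases take values in a compact group whose characters are the $e^{i\nu(\cdot)}$. It follows that $(A^\eps,w^\eps,\theta^\eps)$ and $(A,w,\theta^B+P)$ converge in law to the same limit.

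The product over $0<\tau_{ik}\le\tau$, $|b_{ik}|\le R$ is a continuous function of these variables, except on a null set of $(A,w)$. By Lemma \ref{product} and the remark after \eqref{limit}, truncation costs $O(\tau/R)$ in both models. Letting $R\to\infty$, we see that all joint moments of the $J$ copies of $Z^\eps$, and of $Z_B$, have the same limits. The case $J=1$ is part (2).

Next, $\E\prod_i\cN^\eps(\tau_i)=\E\prod_iZ^\eps(\tau_i;p_i)$, and the same identity holds for $\cN_B$. So the finite-dimensional distributions of $\cN^\eps$ and $\cN_B$ have the same limits. The $\cN^\eps$ are tight as $\eps\downarrow0$ by Lemma \ref{product}. The $\cN_B$ are uniformly Lipschitz by \eqref{LZf} and the intensity of \eqref{points}. This proves (1). Finally, the model \eqref{limit} involves neither $V$ nor the density of $F$, and \eqref{fiber} does not involve $\varphi$.
\end{proof}

To prove the proposition we split $g$ at a frequency comparable to $1/r$. Let $g_M$ have Fourier coefficients $\varphi(|m|/M)\hat g(m)$, and put
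\[
N=\frac1{Br}.
\]
For $M\ge1$ and $M\le M'\le4M$,
\begin{equation}\label{LP}
|\partial^\alpha(g_{M'}-g_M)|\lesssim M^{|\alpha|-1}(1+M\rho)^{-3}.
\end{equation}
Indeed, this derivative is $M^{|\alpha|}$ times the convolution of $g$ with a Schwartz kernel of scale $1/M$ whose moments all vanish. Where $\rho\le1/M$, use $g\lesssim\rho$. Elsewhere, subtract from $g(p+y)$ its cubic Taylor polynomial in $y$. By \eqref{symbol}, the remainder is $O(|y|^4\rho(p)^{-3})$ for all $y$.

\subsection{High frequencies}
Let $\Theta^B_{ik}$ be defined by \eqref{labels}, with $g-g_N$ in place of $g$.

\begin{lemma}\label{high}
As $\eps\downarrow0$, $(A^\eps,w^\eps,\Theta^B)\to(A,w,\theta^B)$ in law, jointly for finitely many $B$.
\end{lemma}

\begin{proof}
Summing \eqref{LP} gives $|g-g_N|\lesssim Br(1+\rho/Br)^{-3}$. Restrict to a bounded range of $\tau$. In the integral, keep only the pieces $|s-\tau_{ik'}/r|\le Rr$ with $|b_{ik'}|\le R$. On the rest $\rho\ge Rr$, so the mean of its absolute value is at most
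\[
Cr^{-3}\int_{\cB\cap\{\rho\ge Rr\}}(Br)^4\rho^{-3}\,dp\lesssim B^4/R .
\]
For $k'\in\cK$ we have $r^{-1}g(k'+ry)\to2|y|$ locally uniformly, and $r^{-1}g(k'+ry)\lesssim|y|$. Hence $r^{-1}(g-g_N)(k'+ry)$ converges locally uniformly to a radial function. Since $|y|$ has Fourier transform $-1/(4\pi^2|\xi|^3)$ away from $\xi=0$, this function has Fourier transform $-(1-\varphi(B|\xi|))/(2\pi^2|\xi|^3)$. Its integral along a line at distance $|b|$ from the origin is therefore $f_B(b)$.

As $\eps\downarrow0$ and then $R\to\infty$, each piece thus contributes $f_B(b_{ik'})$, with the sign given by the orientation of the integral. The piece $k'=k$ contributes half of this. By \eqref{equi}, the probability that another piece contains an endpoint of the integral tends to zero. The truncated sums in \eqref{thetaB} are almost everywhere continuous in $(A,w)$, so \eqref{equi} gives the lemma.
\end{proof}

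\subsection{Low frequencies}
Let $\bar g>0$ be the mean of $g$. For almost every $e$, the equation $e\cdot\nabla U_M=g_M-\bar g$ has the solution
\[
U_M(p)=\sum_{m\ne0}\varphi(|m|/M)\frac{\hat g(m)}{2\pi i\,m\cdot e}\,e^{2\pi im\cdot p}.
\]
This function is odd, because $g$ is even.

\begin{lemma}\label{small}
For $M\ge1$ there are functions $Y_M(e)\ge0$, with $\int Y_M^{1/2}de\lesssim1$, such that for $|\alpha|\le3$ and $M\le M'\le4M$,
\[
\sup_{\rho(p)\le1/M}|\partial^\alpha(U_{M'}-U_M)(p)|\le M^{|\alpha|-2}Y_M(e).
\]
\end{lemma}

\begin{proof}
Put $U=M^{3-|\alpha|}\partial^\alpha(U_{M'}-U_M)$ and $G=e\cdot\nabla U$. By \eqref{LP}, $|G|\lesssim M^2(1+M\rho)^{-3}$. So $|\hat G|\lesssim1$, and $\hat G$ is supported in $M\le|m|\le8M$. Take $\omega\in C_c^\infty(0,1)$ with integral $1$. Then
\[
U(p)=\int\omega(s)U(p+Mse)\,ds-\int\omega(s)\int_0^{Ms}G(p+ye)\,dy\,ds .
\]
The first term is at most a constant times
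\[
X_1=\sum_{M\le|m|\le8M}|m\cdot e|^{-1}(1+M|m\cdot e|)^{-2}.
\]
The square root of each summand has integral $O(M^{-3/2})$ in $e$. Hence $\int X_1^{1/2}de\lesssim M^{1/2}$. When $\rho(p)\le1/M$, the second term is at most a constant times
\[
X_2=\sum_\pm\int_0^MM^2\big(1+M\rho(\pm K+ye)\big)^{-3}dy .
\]
In polar coordinates, $\int X_2\,de$ is an integral over the disc $|\kappa|\le M$ with weight $|\kappa|^{-1}$. The Dirac point at the center contributes $O(M)$. One at distance $d>0$ contributes $O(1/d)$. Hence $\int X_2\,de\lesssim M$. Take $Y_M=C(X_1+X_2)/M$.
\end{proof}

Write $\partial_\perp=e^\perp\cdot\nabla$ and $Q_N=\partial_\perp^2U_N(K)$. Sum Lemma \ref{small} over dyadic $M$, using subadditivity of the square root. We find that $U_\infty(K)=\lim_nU_{2^n}(K)$ exists for almost every $e$, and that, uniformly in $N\ge2$,
\begin{equation}\label{sizes}
\begin{gathered}
U_N(K)=U_\infty(K)+O_P(N^{-2}),\qquad \nabla U_N(K)=O_P(1),\\
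Q_N=O_P(\ln^2N),\qquad \sup_{\rho\le1/N}|\nabla^3U_N|=O_P(N).
\end{gathered}
\end{equation}
The second derivative is the borderline case, and it is responsible for the term $\sigma(a+q)$ in \eqref{poly}. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{diverge}
For every $C_1>0$, the measure of $\{e:|Q_N|\le C_1\}$ tends to zero as $N\to\infty$.
\end{lemma}

\subsection{Proof of Proposition \ref{phases}}
If $\sum_k\nu_{ik}\ne0$ for some $i$, both expectations vanish on averaging over $c_i$. So assume that all these sums are zero.

The integral in \eqref{labels} ends at the point $\tilde k-rb_{ik}e^\perp$. Hence
\[
\Theta_{ik}=\Theta^B_{ik}+r^{-3}\bar g\,\tau_{ik}+r^{-2}\big[U_N(\sigma_kK-rb_{ik}e^\perp)-U_N(p_i)\big].
\]
The terms $U_N(p_i)$ cancel in $\nu(\Theta)$. Taylor expansion at $\pm K$ and the oddness of $U_N$ give
\begin{equation}\label{expand}
\begin{split}
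\nu(\Theta)={}&\nu(\Theta^B)+r^{-3}\bar g\,\nu(\tau)+r^{-2}U_N(K)\,\nu(\sigma)\\
&-r^{-1}\partial_\perp U_N(K)\,\nu(b)+\tfrac12Q_N\,\nu(\sigma b^2)+\mathcal E .
\end{split}
\end{equation}
By \eqref{equi}, the event that $|b_{ik}|\le B$ on the support of $\nu$ has probability close to $1$ when $B$ is large. On this event $r|b_{ik}|\le1/N$, so \eqref{sizes} gives
\begin{equation}\label{err}
\mathcal E=O_P(rN)=O_P(1/B).
\end{equation}

\emph{Resonant $\nu$.} By \eqref{labels}, $\tau_{ik}$ and $b_{ik}$ are affine in $k$, with linear parts independent of $i$. So \eqref{res} gives
\[
\nu(\tau)=\nu(b)=\nu(\sigma)=\nu(\sigma b^2)=0,\qquad\text{and hence}\qquad\nu(\Theta)=\nu(\Theta^B)+\mathcal E .
\]
For each copy, $\nu$ has sum zero on each of the cosets $\pm K+\Lambda^*$. Therefore $e^{i\nu(\pi)}=\varpi(T^{-1}\nu(k))=1$. The proposition now follows from \eqref{err} and Lemma \ref{high}.

\emph{Non-resonant $\nu$.} We claim that $|\nu(\Theta)|\to\infty$ in probability. Fix a large $B$. Then $\nu(\Theta^B)+\mathcal E=O_P(1)$ on the event above.

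Suppose first that $\nu(k)\ne0$. Then $\nu(\tau)$ is the first component of $A^\eps\nu(k)$, whose limit law has no atom at $0$. By \eqref{sizes}, the term of order $r^{-3}$ dominates \eqref{expand}.

Suppose instead that $\nu(k)=0$. Then $\nu(\tau)=\nu(b)=0$, and
\[
\nu(\Theta)=r^{-2}U_\infty(K)\,\nu(\sigma)+\tfrac12Q_N\,\nu(\sigma b^2)+O_P(1).
\]
One of the conditions in \eqref{res} which contain $\sigma$ must fail. Expanding the square shows that $\nu(\sigma b^2)$ is then a nonzero polynomial in $w^\eps$ and the second row of $A^\eps$. So its limit law has no atom at $0$. Where $U_\infty(K)\nu(\sigma)\ne0$, the first term dominates, by \eqref{sizes}. Elsewhere the first term vanishes, and the second diverges by Lemma \ref{diverge}. This proves the claim.

It remains to turn divergence into cancellation. Replace $F$ by $F/(1+\delta y)$, where $y$ is independent and uniform on $[0,1]$. As $\delta\downarrow0$, the resulting change in the law of $F$ tends to zero in total variation. By \eqref{equi}, outside an event whose limiting probability tends to zero with $\delta$, the matrix $T$ is unchanged and $A^\eps$ changes by a quantity tending to zero with $\delta$. When $T$ is unchanged, so are $w^\eps$, the points $\tilde k$, and the integrals $r^2\Theta_{ik}$. Thus $\nu(\Theta)$ is multiplied by $1+\delta y$. Averaging over $y$ gives
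\[
\limsup_{\eps\downarrow0}\big|\E\,\Psi e^{i\nu(\theta^\eps)}\big|\le o_\delta(1)+\|\Psi\|_\infty\limsup_{\eps\downarrow0}\E\min\Big(1,\frac2{\delta|\nu(\Theta)|}\Big)=o_\delta(1).
\]
Let $\delta\downarrow0$. This completes the proofs of Proposition \ref{phases} and Theorem \ref{main}. \qed

\begin{remark}\label{coset}
For resonant $\nu$, Lemma \ref{high} and \eqref{err} show that $\nu(\theta^B)$ is Cauchy in probability as $B\to\infty$. So, for the limiting phases $\theta$, the character $e^{i\nu(\theta)}$ is a function of $(A,w)$. Every non-resonant character has conditional mean zero. For $J=1$, this says that $\theta$ is conditionally uniform on a coset of the torus \eqref{poly}.
\end{remark}

\section{Proof of Theorem \ref{props} on the properties of the limit}

We prove both statements for $\cN_B$, uniformly in $B$. They pass to the limit because $\cN_B$ is bounded and the event in (2) is closed.

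The lattices $A\Lambda^*$ and $(A^{t})^{-1}\cL$ are Haar-random unimodular lattices. By Siegel's theorem \cite{Sg}, the mean number of nonzero vectors of such a lattice in a Borel set equals its area. For primitive vectors, the mean is $6/\pi^2$ times the area.

Inserting a factor $S$ into a product of $SU(2)$ matrices on the left or right changes the modulus of the off-diagonal entry by at most $|S_{12}|$. Let $\Omega=(0,\tau]\times[-R,R]$ and
\[
\Sigma=\sum_{0<\tau_k\le\tau,\ |b_k|>R}e^{-\pi b_k^2/2},\qquad\text{so that}\quad\E[\Sigma\mid A]\lesssim\tau e^{-\pi R^2/2}.
\]
If $\Omega$ contains at most one of the points \eqref{points}, then
\begin{equation}\label{one}
\Big|Z_B(\tau)-\sum_{(\tau_k,b_k)\in\Omega}e^{-\pi b_k^2}\Big|\le2\Sigma .
\end{equation}

(1) Differences of points of $\cK$ lie in $\frac13\Lambda^*$. Averaging over $w$ and then using Siegel's theorem, the mean number of pairs of distinct points in $\Omega$ is $O(\tau^2R^2)$. So \eqref{one} gives
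\[
\E Z_B(\tau)=2\tau+O(\tau e^{-\pi R^2/2}+\tau^2R^2).
\]
Take $R^2=\ln1/\tau$.

(2) We may assume $\delta<1$. Put $\delta'=\delta/24$ and $R=C_\delta\sqrt{\ln\tau}\ge1$, with $C_\delta$ so large that $2\E[\Sigma\mid A]\le\delta/2$. Suppose that $\xi=(A^t)^{-1}m$, for some $m\in\cL\setminus\{0\}$, lies in the rectangle $|\xi_1|\le\delta'/\tau$, $|\xi_2|\le\delta'/R$. Then $|3\xi\cdot y|\le6\delta'$ for $y\in\Omega$, whereas
\[
3\xi\cdot(\tau_k,b_k)\in\Z-3m\cdot w .
\]
Since $3m\cdot w$ is uniform modulo $1$, the set $\Omega$ is occupied with conditional probability at most $12\delta'$. By \eqref{one}, applied at all times up to $\tau$, we get $\sup_{[0,\tau]}\cN_B\le\delta$.

The rectangle has area less than $2$, so it contains at most one pair $\pm\xi$ of primitive vectors. By Siegel's theorem it contains one with probability $12\delta'^2/(\pi^2\tau R)$. \qed

\section{Proof of Theorem \ref{turn} on the rate equation in a turning field}

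The path is $p+\eps^{-1/2}(C(s)-C(0))$. By the last assertion of Lemma \ref{product}, it suffices to treat one value $s_*\in(0,1)$. Let $\tau_*$ be the corresponding kinetic time. We take the limits $\eps\downarrow0$, $M\to\infty$ and $R\to\infty$, in this order.

Choose disjoint closed rational intervals $I_1<\dots<I_M$ in $(0,s_*)$, called windows. Each has length at most $1/M$, and so does the complement of their union in $[0,s_*]$. For each window, select a function $\phi_j$ which equals $1$ on it and vanishes on the other windows. Let $x_i\in\R^2$ be its coefficient in $C$. For each gap between consecutive windows, select a nonzero $\phi_j\ge0$ supported in that gap. Let $y_i\in\R$ be its coefficient in $\eta$. Let $\mathcal G$ be generated by all remaining coefficients. On the windows, $C'$ and $\eta$ are $\mathcal G$-measurable. In particular $\tau_*$ is within $O(1/M)$ of a $\mathcal G$-measurable variable.

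\emph{Step 1: two near passages in one window are rare.} Suppose there are near passages at distinct $s,s'\in I_i$. Then $|s-s'|\ge c\sqrt\eps$. Moreover, the vector
\[
\eps^{-1/2}(C(s'')-C(s))
\]
is within $O(R\sqrt\eps)$ of $\frac13\Lambda^*$ whenever $|s''-s'|\le\eps$. This last condition does not involve $p$. For fixed $s$ and $s''$, the coefficient of $\phi_0$ makes the vector uniform on a square of side $2\lambda_0|s''-s|/\sqrt\eps$. So, for fixed $s$, the probability that the condition holds for some such $s'$ is at most
\[
\frac C\eps\int_{c\sqrt\eps/2}^{2/M}R^2\eps\Big(1+\frac\eps{\lambda_0^2y^2}\Big)dy\lesssim\frac{R^2}M+o(1).
\]
By \eqref{flux}, which holds for every field, the mean number of near passages that share a window with another one is $O(R^3/M)+o(1)$.

Now take two copies, with independent uniform $p$ and $p'$. The probability that both have a near passage in the same window is $O(R^2/M)$. The probability of a near passage outside the windows is $O(R/M)$. Up to errors which vanish in our limits, we may therefore keep only the passages in windows in \eqref{approx}. We may also assume that each window contains at most one passage of the two copies together. This event does not depend on the $y_i$.

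\emph{Step 2: the clock removes interference.} Let $\delta_i$ and $\delta_i'$ be the increments of $\Theta$ across gap $i$ for the two copies. We have $d\Theta=v\eps^{-3/2}g\,\eta\,ds$, and the path does not depend on $\eta$. So $\delta_i$ and $\delta'_i$ are affine in $y_i$ and independent of the other $y_j$. Their slopes are at least $c_M\eps^{-3/2}$. Indeed, for small $\eps$ the path spends a fixed proportion of any given $s$-interval in $\{\rho\ge c\}$.

Represent $SU(2)$ by rotations of $\R^3$. Then $1-2|Y_{12}|^2$ is the $(3,3)$ entry of the rotation associated with $Y$. A phase difference $\theta$ between consecutive passages acts as a rotation about the third axis. This rotation is $\sum_{n=0,\pm1}e^{in\theta}\Pi_n$, where $\Pi_0$ projects on the axis.

Consequently, for the truncated product, $1-2Z$ is a linear combination of the functions $\exp(i\sum n_i\delta_i)$, $n_i\in\{0,\pm1\}$, with coefficients independent of the $y_i$. Here $n_i=0$ before the first passage, and $n_i$ changes only across a window containing a passage. The constant term is $\prod_i(1-2X_i)$. We define $X_i=e^{-\pi b^2}$ if the copy has exactly one near passage in $I_i$, with impact parameter $b$, and $X_i=0$ otherwise.

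Consider a nonconstant term of $(1-2Z)(1-2Z')$, and take the first gap with $(n_i,n_i')\ne(0,0)$. The preceding window contains at most one passage, so exactly one of $n_i,n_i'$ is nonzero. The average of the term over $y_i$ is therefore $O_M(\eps^{3/2})$. Only $\prod(1-2X_i)(1-2X_i')$ survives. For one copy, likewise, only $\prod(1-2X_i)$ survives.

\emph{Step 3: the curve makes the windows independent.} Given $\mathcal G$, the variable $X_i$ is a periodic function of $p+\eps^{-1/2}x_i$. The shifts $\eps^{-1/2}x_i$ are independent, and their laws modulo $\Lambda^*$ tend to the uniform law in total variation. Let $\mu_i=O(R/M)$ be the mean of this periodic function. Let $\mu_i'\ge0$ be the mean of its product with its translate by $p'-p$. The average of $\mu'_i$ over $p'-p$ is $\mu_i^2$.

Averaging over the $x_i$ turns the two surviving products into $\prod(1-2\mu_i)$ and $\prod(1-4\mu_i+4\mu_i')$, up to $o(1)$. We have $\sum\mu_i^2\lesssim R^2/M$. By \eqref{flux} and Step 1, $\sum\mu_i-2\tau_*\to0$ in mean. Hence the conditional expectations of $1-2\cN^\eps$ and of its square, given $\mathcal G$, are $e^{-4\tau_*}$ and $e^{-8\tau_*}$, up to errors which vanish in mean. It follows that
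\[
\E\big(1-2\cN^\eps(\tau_*)-e^{-4\tau_*}\big)^2\to0 ,
\]
which proves the theorem. \qed

\appendix

\section{Proof of Lemma \ref{diverge} on the divergence of the quadratic phase}\label{app}

\subsection{Reduction to a lattice sum}
By \eqref{symbol},
\[
\hat g(m)=-\frac{\cos(2\pi m\cdot K)}{\pi^2|m|^3}+O(|m|^{-4}).
\]
The main term comes from the two exact cones. The remainder is estimated as in \eqref{LP}, with one more power of $\rho$. Also $Q_N=\Delta U_N(K)-e\cdot\nabla g_N(K)$, and the last term is bounded because $g$ is Lipschitz.

Let $\chi(m)=\frac2{\sqrt3}\sin(2\pi m\cdot K)\in\{0,\pm1\}$. When $\chi(m)\ne0$, the cosine above equals $-\frac12$. The series $\sum|m|^{-2}|m\cdot e|^{-1}$ converges for almost every $e$, since its $3/4$-th power is integrable. Therefore, for a constant $c\ne0$,
\[
\sup_N|Q_N-c\,\Phi_N|<\infty\ \text{ a.e.},\qquad
\Phi_N(e)=\sum_{m\ne0}\chi(m)\frac{a_N(m)}{m\cdot e},\quad a_N(m)=\frac{\varphi(|m|/N)}{|m|}.
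\]
By Lemma \ref{small}, $\sup_{N\le N'\le4N}|Q_{N'}-Q_N|=O_P(1)$. It thus suffices to show that, for every $C_2$, the measure of
\[
\mathcal A_N=\{e:|\Phi_{N'}(e)|\le C_2\text{ for all }N'\in[N,4N]\}
\]
tends to zero. We will see that near a rational direction $\Phi$ is, up to a small error, a pole plus a periodic function of that pole. Such a sum is rarely bounded.

\subsection{Near a rational direction}
Fix a primitive $m_0\in\cL$ with $\chi(m_0)\ne0$ and $M=|m_0|$ large. Put $u=m_0/M$. Complete $m_0$ to a basis of $\cL$ by a vector $m_1=y_1u+u^\perp/M$. Then
\[
m=lm_0+jm_1=yu+\frac jMu^\perp,\qquad y=lM+jy_1 .
\]
Parametrize the directions near $u^\perp$ by a real number $x$, $|x|\ge2$:
\[
e=\lambda^{-1}\Big(u^\perp+\frac u{M^2x}\Big),\qquad\lambda=(1+M^{-4}x^{-2})^{1/2}.
\]
With $y_j^*=-jMx$, we have
\begin{equation}\label{div}
\frac1{m\cdot e}=\frac{\lambda M^2x}{y-y_j^*}=\frac{\lambda Mx}{l+j(x+y_1/M)} .
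\end{equation}
Fix $X\ge3$, let $x$ range over $[X,2X]$ or over $[-2X,-X]$, and take $N'=N\lambda|x|/X\in[N,4N]$. We claim that, for $N$ large depending on $m_0$ and $X$, and for almost every such $x$,
\begin{equation}\label{claim}
\Phi_{N'}(e)=c_0\chi(m_0)\,x+\Xi_N(x)+O(\ln M).
\end{equation}
Here $c_0=2(1-2^{-2}+4^{-2}-5^{-2}+\cdots)>0$, the function $\Xi_N$ has period $3$, and the implied constant is independent of $m_0$, $X$ and $N$.

By \eqref{div}, the row $j=0$ contributes $\lambda x\,(c_0\chi(m_0)+o(1))=c_0\chi(m_0)x+O(1)$.

For $j\ne0$, let $a_j(y)$ be the restriction of $a_{N'}$ to row $j$. The point of this row with $y=y_j^*$ has length $\lambda|j|M|x|$. If we replace $a_j(y)$ by $a_j(y_j^*)$, the rows $j\ne0$ contribute exactly
\[
\operatorname{sgn}(x)\sum_{j\ne0}\frac{\varphi(|j|MX/N)}{|j|}\sum_{l\in\Z}\frac{\chi(lm_0+jm_1)}{l+j(x+y_1/M)} .
\]
The sum over $j$ is finite. The sum over $l$ converges, because $\chi(lm_0+jm_1)$ has period $3$ and mean zero in $l$. The substitution $l\mapsto l-3j$ shows that the whole expression has period $3$ in $x$.

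The error in this replacement is $\lambda\sum_{j\ne0}\sum_l\chi(m)h_j(y)$, where
\[
h_j(y)=M^2x\,\frac{a_j(y)-a_j(y^*_j)}{y-y_j^*}.
\]
Consider first the terms with $|y|\ge M$. Summation by parts bounds their sum over $l$ by a constant times the supremum plus the total variation of $h_j$ on $\{|y|\ge M\}$. We use $|a_j^{(n)}|\lesssim|m|^{-1-n}$.
\begin{itemize}
\item Where $|y-y_j^*|\le|y_j^*|/2$, the supremum and the variation of $h_j$ are $O(M^2|x|/|y_j^*|^2)=O(j^{-2})$.
\item Elsewhere, $M^2x/(y-y_j^*)$ has supremum and variation $O(M/|j|)$. Those of $a_j(y)-a_j(y_j^*)$ are $O(\min(1/M,M/|j|))$.
\end{itemize}
These terms therefore contribute at most a constant times
\[
\sum_{j\ne0}\big(j^{-2}+\min(|j|^{-1},M^2j^{-2})\big)\lesssim\ln M .
\]
Each row has at most two points with $|y|<M$. At such a point $|y|a_j(y)\le1$, and so $h_j(y)=Ma_j(y)/j+O(j^{-2})$. Since $a_j\le M/|j|$, the sum of $\chi(m)Ma_j(y)/j$ over these points converges as $N\to\infty$, uniformly in $x$. Its limit is $O(M^2)$ and does not depend on $x$. As $\lambda=1+O(M^{-4})$, we may absorb it in $\Xi_N$. This proves \eqref{claim}.

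\subsection{A covering argument}
By \eqref{claim}, the points $x$ in a given residue class modulo $3$ for which $e\in\mathcal A_N$ lie in an interval of length $O(C_2+\ln M)$. So $\mathcal A_N$ occupies a proportion $O((C_2+\ln M)/X)$ of $\pm[X,2X]$. On this interval the angular measure is comparable to a constant multiple of $dx$.

Let $I(m_0)$ be the closed arc about $u^\perp$ on which $|x|\ge\ln M\ln\ln M$. Decomposing it dyadically in $x$ and using dominated convergence gives
\begin{equation}\label{arc}
\limsup_{N\to\infty}\frac{|\mathcal A_N\cap I(m_0)|}{|I(m_0)|}\lesssim\frac{C_2+\ln M}{\ln M\ln\ln M}.
\end{equation}

The arc $I(m_0)$ has length comparable to $(M^2\ln M\ln\ln M)^{-1}$. Choose a basis of $\cL$ in which $\chi(m)\ne0$ means that the first coordinate $n$ of $m$ is not divisible by $3$. We use the theorem of Duffin and Schaeffer \cite{DS}. It says that if $f\ge0$, $\sum f(n)=\infty$, and
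\[
\limsup_{L\to\infty}\ \sum_{n\le L}f(n)\frac{\phi(n)}n\Big/\sum_{n\le L}f(n)>0,
\]
where $\phi$ is Euler's function, then for almost every $\alpha$ there are infinitely many coprime pairs $(l,n)$ with $|n\alpha-l|<f(n)$. For any $c'>0$, take $f(n)=c'/(n\ln n\ln\ln n)$ for large $n$ prime to $3$, and $f(n)=0$ otherwise. The hypotheses hold by partial summation, since $\phi(n)/n$ has positive mean on these integers.

It follows that almost every $e$ lies in infinitely many arcs $I(m_0)$. By Vitali's covering theorem, finitely many disjoint arcs, with $M$ as large as we please, cover the circle up to a set of arbitrarily small measure. Now \eqref{arc} gives $|\mathcal A_N|\to0$. \qed

\begin{thebibliography}{99}
\bibitem{ACM} D. Allor, T. D. Cohen, D. A. McGady, \emph{The Schwinger mechanism and graphene}, arXiv:0708.1471.
\bibitem{BFH} B. Borda, L. Fr\"uhwirth, M. Hauke, \emph{Limit laws for cotangent and Diophantine sums}, arXiv:2308.12085.
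\bibitem{BGW} J. Bourgain, F. Golse, B. Wennberg, \emph{On the distribution of free path lengths for the periodic Lorentz gas}, Comm. Math. Phys. 190 (1998).
\bibitem{CS} R. Carles, C. Sparber, \emph{Semiclassical wave packet dynamics in Schr\"odinger equations with periodic potentials}, Discrete Contin. Dyn. Syst. B 17 (2012).
\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{The level crossing problem in semi-classical analysis I}, Ann. Inst. Fourier 53 (2003).
\bibitem{CMC} P. J. D. Crowley, I. Martin, A. Chandran, \emph{Half-integer quantized topological response in quasiperiodically driven quantum systems}, arXiv:1908.08062.
\bibitem{DF} D. Dolgopyat, B. Fayad, \emph{Deviations of ergodic sums for toral translations I. Convex bodies}, Geom. Funct. Anal. 24 (2014).
\bibitem{DM} B. D\'ora, R. Moessner, \emph{Non-linear electric transport in graphene: quantum quench dynamics and the Schwinger mechanism}, arXiv:0909.2528.
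\bibitem{DS} R. J. Duffin, A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941).
\bibitem{EM} A. Eskin, C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).
\bibitem{FLW} C. L. Fefferman, J. P. Lee-Thorp, M. I. Weinstein, \emph{Honeycomb Schr\"odinger operators in the strong binding regime}, Comm. Pure Appl. Math. 71 (2018); arXiv:1610.04930.
\bibitem{FG} C. Fermanian Kammerer, P. G\'erard, \emph{Mesures semi-classiques et croisement de modes}, Bull. Soc. Math. France 130 (2002).
\bibitem{FM} C. Fermanian Kammerer, F. M\'ehats, \emph{A kinetic model for the transport of electrons in a graphene layer}, J. Comput. Phys. 327 (2016).
\bibitem{Ha} G. A. Hagedorn, \emph{Molecular propagation through electron energy level crossings}, Mem. Amer. Math. Soc. 111 (1994).
\bibitem{Ka} T. Kato, \emph{On the adiabatic theorem of quantum mechanics}, J. Phys. Soc. Japan 5 (1950).
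\bibitem{Ke} H. Kesten, \emph{Uniform distribution mod 1}, Ann. of Math. 71 (1960).
\bibitem{KB} A. R. Kolovsky, E. N. Bulgakov, \emph{Wannier--Stark states and Bloch oscillations in the honeycomb lattice}, arXiv:1210.7406.
\bibitem{LT} C. Lasser, S. Teufel, \emph{Propagation through conical crossings: an asymptotic semigroup}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{MS} J. Marklof, A. Str\"ombergsson, \emph{The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems}, Ann. of Math. 172 (2010).
\bibitem{PST} G. Panati, H. Spohn, S. Teufel, \emph{Effective dynamics for Bloch electrons: Peierls substitution and beyond}, Comm. Math. Phys. 242 (2003).
\bibitem{SAN} S. N. Shevchenko, S. Ashhab, F. Nori, \emph{Landau--Zener--St\"uckelberg interferometry}, Phys. Rep. 492 (2010).
\bibitem{Sg} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945).
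\bibitem{Si} Ya. G. Sinai, \emph{Poisson distribution in a geometric problem}, Adv. Soviet Math. 3 (1991).
\bibitem{Ta} L. Tarruell, D. Greif, T. Uehlinger, G. Jotzu, T. Esslinger, \emph{Creating, moving and merging Dirac points with a Fermi gas in a tunable honeycomb lattice}, Nature 483 (2012).
\bibitem{Te} S. Teufel, \emph{Adiabatic Perturbation Theory in Quantum Dynamics}, Lecture Notes in Math. 1821, Springer, 2003.
\bibitem{WW} A. Watson, M. I. Weinstein, \emph{Wavepackets in inhomogeneous periodic media: propagation through a one-dimensional band crossing}, Comm. Math. Phys. 363 (2018); arXiv:1709.05575.
\bibitem{Ze} C. Zener, \emph{Non-adiabatic crossing of energy levels}, Proc. Roy. Soc. London A 137 (1932).
\end{thebibliography}

\end{document}
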